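\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Optimal moduli of continuity for the gradient\\ in the level set mean curvature flow equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\maketitle

\begin{abstract}
Viscosity solutions of the level set equation for motion by mean curvature are Lipschitz continuous when the initial datum is smooth. We decide whether they must be of class $C^1$. In every dimension $n\ge 3$ the answer is negative: corners form for an open set of smooth data, which contains a truncated quartic polynomial. Thus the Lipschitz estimate is optimal. The plane is a borderline case. There we prove that the spatial gradient is continuous, with modulus $1/\log(1/h)$, provided the level curves of the datum have bounded length, as they do for real analytic and for Morse data. This modulus is optimal as well. It is attained in the presence of a nondegenerate saddle, so planar solutions need not be $C^{1,\alpha}$ for any $\alpha>0$.
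\end{abstract}

\section{Introduction}

The purpose of this article is to find the best regularity, in the space variables, of solutions to
\begin{equation}\label{eq}
u_t=\Delta u-\frac{D^2u(\nabla u,\nabla u)}{|\nabla u|^2}\quad\text{in }\R^n\times(0,\infty),\qquad u(\cdot,0)=u_0,
\end{equation}
when $u_0$ is smooth. Each level set of $u$ moves by its mean curvature, and $1/|\nabla u|$ measures the spacing between neighbouring fronts. Continuity of $\nabla u$ therefore tells how the evolution of a front depends on the initial level, also after singularities have formed.

We always take $n\ge2$ and assume that $u_0$ is of class $C^\infty$ and constant outside a compact set. Such data will be called \textit{admissible}.

Equation \eqref{eq} was put forward as a computational device by Osher and Sethian \cite{OS}. Evans and Spruck \cite{ES} and Chen, Giga and Goto \cite{CGG} proved that it has a unique viscosity solution, which is Lipschitz continuous for admissible data. There is no smoothing across level sets, because a continuous function of a solution is again a solution. Any further regularity has to be inherited from $u_0$.

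Much is known for fronts that advance monotonically. In that case $u+t$ is the arrival time of a mean convex flow. Huisken \cite{H} showed that the arrival time of a convex hypersurface is $C^2$. It is $C^3$ in the plane, by Kohn and Serfaty \cite{KS}, but not always in higher dimensions, by \v{S}e\v{s}um \cite{S}. Ilmanen \cite{I} found a mean convex example which is not $C^2$. Colding and Minicozzi \cite{CM1,CM2} proved that the arrival time is always twice differentiable, with bounded second derivatives, and characterized when it is $C^2$.

For general data a level set may develop an interior. This happens for a figure eight \cite{ES} and for wide double cones \cite{ACI}. Fattening alone does not preclude differentiability, as $u$ may leave its plateau with zero slope. To our knowledge it has not been decided, in any dimension, whether solutions with smooth data are $C^1$.

Our first result, Theorem \ref{corner}, gives a negative answer for all $n\ge3$. Write $x=(x',z)\in\R^{n-1}\times\R$. If $u_0$ is a truncation of
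\[
z^2-z^4-\eta^2|x'|^2,\qquad \eta=\frac1{10n^2},
\]
or any admissible datum which is $C^2$-close to it, then $u(\cdot,t)$ has a point of non-differentiability for almost every small $t>0$.

The plane behaves differently. In Theorem \ref{log} we show that, for $n=2$ and $t>0$,
\[
|\nabla u(x,t)-\nabla u(y,t)|\lesssim\frac1{\log(1/|x-y|)}.
\]
Here we need one hypothesis: the regular level curves of $u_0$ must have bounded length. This holds for truncations of real analytic functions and of Morse functions, but we have not been able to dispense with it for arbitrary smooth data. Theorem \ref{sharp} shows that the logarithm cannot be improved, even for a quartic polynomial.

The dichotomy has a simple origin. Near a nondegenerate saddle, $1/|\nabla u_0|$ is of order $1/|x|$, and this function is integrable on the critical level set exactly when $n\ge3$. In the plane each dyadic scale contributes the same amount to the integral. The flow spreads the resulting logarithm along the whole curve, and this forces the gradient to vanish at the critical level.

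Several tools are borrowed. Comparison with time shifts is the usual device for mean convex fronts, see \cite{ES,BSS}. Our Harnack inequality is proved by the two-point method of Andrews and Clutterbuck \cite{AC}. We also use the non-collapsing estimate of Andrews \cite{A}, in the form given in \cite{ALM}, and the curvature bound of Andrews and Bryan \cite{AB}.

Solutions are always understood in the viscosity sense. We rely on the following standard facts, for which we refer to \cite{CGG,ES,G}.
\begin{itemize}
\item[(F1)] The comparison principle holds in bounded space-time cylinders. It also holds in the whole space for functions which are constant outside a compact set. For admissible data $u$ is Lipschitz continuous.
\item[(F2)] A continuous nondecreasing function of a subsolution is a subsolution, and likewise for supersolutions.
\item[(F3)] Let $n=2$. A smooth Jordan curve $\gamma$ has a smooth embedded curve shortening flow $\gamma(t)$. The enclosed area decreases at rate $2\pi$ until, at time $T(\gamma)$, the curve shrinks to a point \cite{GH,Gr}. If $c$ is a regular value of $u_0$, then $\{u(\cdot,t)=c\}$ consists of the curves $\gamma(t)$, where $\gamma$ is a component of $\{u_0=c\}$ with $T(\gamma)>t$, and of the extinction points of the components with $T(\gamma)=t$.
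\end{itemize}

\section{Optimal Lipschitz regularity in higher dimensions}

In this section $n\ge3$, $x=(x',z)$, $r=|x'|$ and $\eta=1/(10n^2)$. The corner results from two competing effects at a wide double cone. Positive values of $u$ decrease at a definite rate, while negative values cannot reach the axis. The first lemma describes the former effect.

\begin{lemma}\label{decay}
Let $u_0$ be admissible and let $\kappa>0$. Suppose that
\begin{equation}\label{H1}
\Delta u_0(x)-D^2u_0(x)(\nu,\nu)\le-\kappa
\end{equation}
whenever $u_0(x)>0$ and $\nu$ is a unit vector with $\nabla u_0(x)=|\nabla u_0(x)|\nu$. Then
\begin{equation}\label{dec}
u^+(x,t+s)\le\big(u(x,t)-\kappa s\big)^+\qquad\text{for all }x\in\R^n,\ t,s\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{H1}, the function $u_0-\kappa t$ is a supersolution in $\{u_0>0\}\times(0,\infty)$. Near any other point with $t>0$ it is negative. Hence $(u_0-\kappa t)^+$ is a supersolution in $\R^n\times(0,\infty)$, by (F2). Since $u^+$ is the solution with datum $u_0^+$, we obtain
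\[
u^+(\cdot,s)\le(u_0-\kappa s)^+ .
\]
Take the two sides as initial data. The corresponding solutions are $u^+(\cdot,t+s)$ and $(u(\cdot,t)-\kappa s)^+$, and (F1) gives \eqref{dec}.
\end{proof}

The second lemma says that the neck of a wide cone opens up.

\begin{lemma}\label{neck}
Let $u_0$ be admissible, with
\begin{equation}\label{H2}
u_0(0)=0,\qquad u_0\ge\tfrac12z^2-2\eta^2r^2\quad\text{in }\overline B_{1/2}.
\end{equation}
Then there is $t_0>0$ such that $u(x,t)\ge0$ for $|x|\le\frac12$, $r\le\sqrt t$ and $0\le t\le t_0$.
\end{lemma}

\begin{proof}
For $r>0$ put $\sigma=t/r^2$ and
\[
G=r^2+2nt-(2n+1)t^{n+1}r^{-2n}=r^2\big(1+2n\sigma-(2n+1)\sigma^{n+1}\big).
\]
Then $G_r>0$, and $G\le0$ when $\sigma\ge1$. With $\Delta'$ the Laplacian in $x'$,
\[
G_t-\Delta'G=2-(2n+1)\sigma^n\big[n+1-2n(n+3)\sigma\big]>0 .
\]
Indeed, the bracket is negative if $\sigma\ge1/(2n)$, and otherwise the subtracted term is at most $(2n+1)(n+1)(2n)^{-n}<1$.

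Let $\lambda=3\eta$ and $\Psi=z^2-\lambda^2G$. The unit vector $\nu=\nabla\Psi/|\nabla\Psi|$ has only a radial component $\nu_r$ and a vertical one. Therefore
\[
\Psi_t-\Delta\Psi+D^2\Psi(\nu,\nu)=-\lambda^2(G_t-\Delta'G)-\nu_r^2\,(2+\lambda^2G_{rr}).
\]
For $\sigma\le1$ we have $G_{rr}\ge-2n(2n+1)^2$, so $2+\lambda^2G_{rr}\ge0$ by the choice of $\eta$. Thus $\Psi$ is a strict classical subsolution near every point with $r\ge\sqrt t>0$.

Set $v=\min\{\Psi,0\}$, extended by zero to the axis. It vanishes for $r\le\sqrt t$, and by (F2) it is a subsolution in $\R^n\times(0,\infty)$. Since $0\ge v\ge-\lambda^2(r^2+2nt)$, it is continuous up to $t=0$, where it equals $\min\{z^2-9\eta^2r^2,0\}$.

We claim that $v(\cdot,0)<u_0$ in $\overline B_{1/2}\setminus\{0\}$. If $z^2>4\eta^2r^2$, then $u_0>0$. Otherwise $r>0$ and
\[
v(x,0)\le\tfrac12z^2-7\eta^2r^2<u_0(x).
\]
By continuity, $v\le u$ on the parabolic boundary of $B_{1/2}\times(0,t_0]$ for some $t_0>0$. Hence $v\le u$ inside, which proves the lemma.
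\end{proof}

We now fix a smooth nondecreasing function $\chi$, with $\chi(s)=s$ for $s\ge-1$ and $\chi$ constant for $s\le-2$. The two lemmas combine into the main result of this section.

\begin{theorem}\label{corner}
Let $n\ge3$ and $p(x)=z^2-z^4-\eta^2r^2$. There is $\varepsilon>0$ with the following property. If $u_0$ is admissible and $\|u_0-\chi\circ p\|_{C^2(\R^n)}\le\varepsilon$, then there is $t_0>0$ such that, for almost every $t\in(0,t_0)$, the function $u(\cdot,t)$ fails to be differentiable at some point.
\end{theorem}

\begin{proof}
\textit{Step 1: the datum $\chi\circ p$.} It is admissible, because $p\to-\infty$ at infinity. In $\overline B_{1/2}$ it equals $p$, and $p\ge\frac34z^2-\eta^2r^2$ there. This gives \eqref{H2}.

For a unit vector $\nu=(\nu',\nu_z)$, put $\theta=|\nu'|^2$. Then
\begin{equation}\label{op}
\Delta p-D^2p(\nu,\nu)=2\theta(1+\eta^2-6z^2)-2(n-1)\eta^2 .
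\end{equation}
Let $x\ne0$, $p(x)\ge0$ and $\nabla p(x)=|\nabla p(x)|\nu$. We claim that $\theta(1+\eta^2-6z^2)\le\eta^2$. This is clear if $z^2\ge\frac13$. Otherwise $\nabla p(x)\ne0$, and $\eta^2r^2\le z^2(1-z^2)$ yields
\[
\theta=\frac{\eta^4r^2}{\eta^4r^2+z^2(1-2z^2)^2}\le\frac{\eta^2(1-z^2)}{\eta^2(1-z^2)+(1-2z^2)^2}.
\]
The claim then follows from $(1-z^2)(1-6z^2)\le(1-2z^2)^2$. So the right side of \eqref{op} is at most $-2(n-2)\eta^2$, which is negative because $n\ge3$.

\textit{Step 2: nearby data.} The origin is a nondegenerate critical point of $p$. After a small translation and the subtraction of a small constant, we may therefore assume that $u_0=\chi\circ p+\psi$, where $\psi(0)=0$, $\nabla\psi(0)=0$ and $\|\psi\|_{C^2}$ is as small as we wish. Then \eqref{H2} still holds.

So does \eqref{H1}, with $\kappa=(n-2)\eta^2$. If not, it would fail at pairs $(x_j,\nu_j)$ for a sequence $\psi_j\to0$ in $C^2$. Along a subsequence, $(x_j,\nu_j)\to(x,\nu)$ with $p(x)\ge0$. If $x\ne0$, this contradicts Step 1. If $x=0$, we may assume that $x_j/|x_j|\to\omega$. Then $\omega_z^2\ge\eta^2|\omega'|^2$, and $\nu$ is parallel to $(-\eta^2\omega',\omega_z)$. Hence $\theta(1+\eta^2)\le\eta^2$, and \eqref{op} gives a contradiction again.

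\textit{Step 3: the corner.} Let $U(z,t)=u(0,z,t)$. By Lemma \ref{neck} and continuity, there is $t_0>0$ such that, for $t\le t_0$,
\[
U(\cdot,t)\ge0\ \text{ on }[-\tfrac12,\tfrac12],\qquad U(\tfrac14,t)>0 .
\]
By \eqref{dec}, $U(0,t)=0$, and the function
\[
\zeta(t)=\inf\{z\in[0,\tfrac14]:U(z,t)>0\}
\]
is nondecreasing. Moreover $U(\zeta(t),t)=0$, so $\zeta(t)$ is an interior minimum point of $U(\cdot,t)$.

Let $t\in(0,t_0)$ be a point where $\zeta$ has a finite derivative, as almost every point is. For small $s>0$ choose $z_s\in[\zeta(t+s),\zeta(t+s)+s]$ with $U(z_s,t+s)>0$. By \eqref{dec}, $U(z_s,t)\ge\kappa s$. In particular $z_s>\zeta(t)$, while
\[
z_s-\zeta(t)\le\big(\zeta'(t)+1+o(1)\big)s .
\]
Consequently
\[
\limsup_{z\downarrow\zeta(t)}\frac{U(z,t)-U(\zeta(t),t)}{z-\zeta(t)}\ge\frac{\kappa}{\zeta'(t)+1}>0 .
\]
At an interior minimum point this excludes differentiability.
\end{proof}

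\begin{remark}
Lemma \ref{decay} is where the dimension matters. A round cone is strictly mean convex only when $n\ge3$, and the constant $\kappa$ above vanishes for $n=2$.
\end{remark}

\section{Logarithmic gradient estimates in the plane}

From now on $n=2$ and $M=1+\|u_0\|_{C^4}$. A \textit{regular curve} is a connected component of a level set of $u_0$ on which $\nabla u_0$ does not vanish. It is a smooth Jordan curve. Our hypothesis is that
\begin{equation}\label{L}
\text{every regular curve has length at most }L .
\end{equation}
Lengths decrease along the flow. Also $T(\gamma)\le L^2$, by the isoperimetric inequality.

The level curves $\gamma_c$ near a regular curve are regular, and their flows depend smoothly on the level $c$. Let $\nu$ be the unit normal which at time zero points along $\nabla u_0$. Let $\tau$ be a unit tangent, $s$ the arclength and $k$ the curvature, so that $\tau_s=k\nu$. We write $D_t$ for the derivative along normal trajectories and put $\Box=D_t-\partial_s^2$. Recall that
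\[
D_t(ds)=-k^2\,ds,\qquad[D_t,\partial_s]=k^2\partial_s,\qquad\Box k=k^3 .
\]
The normal velocity $\varphi$ of $\gamma_c(t)$ with respect to $c$ solves the linearized equation
\begin{equation}\label{jac}
\Box\varphi=k^2\varphi,\qquad\varphi(\cdot,0)=1/|\nabla u_0| .
\end{equation}
By the maximum principle, $\varphi\ge1/M$. Hence the flows of the curves $\gamma_c$ foliate an open set. On $\gamma_c(t)$ we have $u=c$. This follows from (F3) for regular values, and from Sard's theorem and continuity for the others. Thus
\[
\mathcal G=\{(x,t):x\in\gamma(t)\text{ for a regular curve }\gamma\text{ with }0<t<T(\gamma)\}
\]
is open, $u$ is smooth in $\mathcal G$, and $\nabla u=\nu/\varphi$ there. Finally, \eqref{jac} shows that the \textit{mass}
\[
m(\gamma)=\int_{\gamma(t)}\varphi\,ds=\int_\gamma\frac{ds}{|\nabla u_0|}
\]
does not depend on $t$.

Our aim is the bound $|D^2u|\le\exp(C/|\nabla u|)$ in $\mathcal G$. We begin with a Harnack inequality which requires no control of the curvature.

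\begin{lemma}\label{harnack}
Assume \eqref{L}. For every regular curve $\gamma$ and $0<t<T(\gamma)$,
\[
|\nabla u(\cdot,t)|\le\frac{\sqrt{\pi t}\;e^{L^2/4t}}{m(\gamma)}\qquad\text{on }\gamma(t).
\]
\end{lemma}

\begin{proof}
Write $m=m(\gamma)$. For points $a\le b$ of the universal cover of the curve, moving along normal trajectories, put
\[
Z=\int_a^b\varphi\,ds,\qquad l=\int_a^b ds .
\]
Then $\partial_tZ=\varphi_s(b)-\varphi_s(a)$ and $\partial_tl\le0$. On $[0,L]\times[0,\infty)$ consider
\[
\omega(l,t)=\operatorname{erfc}\Big(\frac{2L-l}{4\sqrt t}\Big)-\operatorname{erfc}\Big(\frac{2L+l}{4\sqrt t}\Big).
\]
It satisfies $\omega_t=4\omega_{ll}$, $\omega_l\ge0$ and $\omega\le1$. It vanishes for $l=0$ and for $t=0$.

Given $\varepsilon>0$, we claim that $W=Z-m\,\omega(l,t)+\varepsilon(1+t)$ is positive whenever $l\le L$. This holds for $t=0$ and for $l=0$. It also holds for $l=L$, since the arc then covers the whole curve and $Z\ge m$. If the claim fails, then by periodicity $W$ has a first zero, and $0<l<L$ there. Moving $a$ and $b$ apart at unit speed, the second derivative test gives
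\[
\varphi_s(b)-\varphi_s(a)\ge4m\,\omega_{ll}.
\]
Therefore $\partial_tW\ge\varepsilon-m\,\omega_l\,\partial_tl>0$, which is impossible at a first zero.

Let $\varepsilon\to0$, divide by $l$, and let $l\to0$. We obtain
\[
\varphi\ge m\,\omega_l(0,t)=m\,\frac{e^{-L^2/4t}}{\sqrt{\pi t}} .\qedhere
\]
\end{proof}

The next lemma contains the borderline integral. A curve of moderate mass must start at least exponentially far from the critical points.

\begin{lemma}\label{mass}
Assume \eqref{L} and let $t_1>0$. There is $C=C(t_1,L,M)$ such that, if $x\in\gamma(t)$, $t_1\le t<T(\gamma)$ and $g=|\nabla u(x,t)|$, then
\[
m(\gamma)\le C/g,\qquad\mu:=\min_\gamma|\nabla u_0|\ge e^{-C/g}.
\]
\end{lemma}

\begin{proof}
The first bound is Lemma \ref{harnack}. The curve $\gamma$ encloses area at least $2\pi t_1$, so its length $\ell$ is at least $\sqrt{t_1}$. Measuring arclength from a point where $|\nabla u_0|=\mu$, we find
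\[
m(\gamma)\ge\int_{-\ell/2}^{\ell/2}\frac{ds}{\mu+M|s|}\ge\frac2M\log\frac{M\ell}{2\mu}.
\]
Since $g\le M$, the second bound follows.
\end{proof}

We shall need two published estimates for a smooth, closed, embedded curve shortening flow $\gamma(t)$.

\begin{itemize}
\item[(E1)] By \cite[Theorem 2]{ALM}, the two functions
\[
x\longmapsto\sup_{y\in\gamma(t)\setminus\{x\}}\ \pm\frac{2(y-x)\cdot\nu(x)}{|y-x|^2}
\]
are viscosity subsolutions of $\Box\psi=k^2\psi$.
\item[(E2)] Suppose that $\gamma(0)$, rescaled to have length $2\pi$, satisfies
\[
d\ge\frac2a\arctan\Big(a\sin\frac l2\Big)
\]
for all pairs of points, where $d$ is their distance and $l$ is the length of the shorter arc between them. By the distance comparison theorem of \cite{AB} and the curvature bound derived from it there, $k^2\le(1+2a^2)(2\pi/\ell(t))^2$, where $\ell(t)$ is the length of $\gamma(t)$.
\end{itemize}

\begin{lemma}\label{discs}
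Let $\gamma$ be a regular curve, $0\le t<T(\gamma)$ and $x\in\gamma(t)$. The two open discs of radius $|\nabla u(x,t)|/M$ which are tangent to $\gamma(t)$ at $x$ do not meet $\gamma(t)$.
\end{lemma}

\begin{proof}
For $x,y\in\gamma$, Taylor's formula gives $|\nabla u_0(x)\cdot(y-x)|\le\frac M2|y-x|^2$. So the functions in (E1) are at most $M\varphi$ at time zero. By \eqref{jac} and comparison, this remains true at later times.
\end{proof}

The following estimate is the core of the section.

\begin{lemma}\label{hessian}
Assume \eqref{L} and let $t_1>0$. There is $C=C(t_1,L,M)$ such that
\[
|D^2u|\le\exp\big(C/|\nabla u|\big)\qquad\text{in }\mathcal G\cap\{t\ge t_1\}.
\]
\end{lemma}

\begin{proof}
Fix $x_*\in\gamma(t_*)$ with $t_1\le t_*<T(\gamma)$, and let $g=|\nabla u(x_*,t_*)|\le M$. All estimates below are on $\gamma(t)$, for $0\le t\le t_*\le L^2$. Call a quantity \textit{tame} if it is bounded there by $e^{C/g}$, for some $C=C(t_1,L,M)$. Constants are tame, and so are sums and products of tame quantities.

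By Lemma \ref{mass}, $m(\gamma)$ and $1/\mu$ are tame. Hence so are the initial values of $k$, of $\varphi$, of their first two arclength derivatives, and of $\nu\cdot\nabla\varphi$. By Lemma \ref{discs}, $\ell(t)\ge\ell(t_*)\ge2\pi g/M$, so $1/\ell(t)$ is tame.

\textit{Step 1: the curvature.} Rescale $\gamma$ to length $2\pi$. By Lemma \ref{discs} it then has reach at least $\rho=2\pi\mu/(ML)$. Consequently, if $d<2\rho$, then $l\le2\rho\arcsin(d/2\rho)$; see \cite{BLW}. We check the hypothesis of (E2) with $a=2/\rho$. It suffices to show that $d\ge\rho\arctan(l/\rho)$.

This is clear if $d\ge2\rho$. Otherwise it follows from the inequality $2\sin y\ge\arctan2y$ on $[0,\pi/2]$, with $y=l/2\rho$. That inequality holds because $\cos y\ge(1+4y^2)^{-1}$ for $y\le1$, and $2\sin1>\pi/2$. We conclude that $|k|\le\Lambda$ for a tame constant $\Lambda\ge1$.

\textit{Step 2: tangential derivatives.} Any solution of $\Box\psi=k^2\psi$ satisfies
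\begin{align*}
\Box\psi_s&=2k^2\psi_s+2kk_s\psi,\\
\Box\psi_{ss}&=3k^2\psi_{ss}+6kk_s\psi_s+2k_s^2\psi+2k\psi k_{ss}.
\end{align*}
The first identity gives
\[
\Box\big(\psi_s^2+4\Lambda^2\psi^2\big)\le-4\Lambda^2\psi_s^2+4\Lambda|k_s\psi\psi_s|+8\Lambda^4\psi^2 .
\]
For $\psi=k$ the right side is at most $8\Lambda^6$. By the maximum principle, $k_s$ is tame.

Let $\Phi\ge1/M$ be the maximum of $\varphi$ for $0\le t\le t_*$. For $\psi=\varphi$ the right side is at most $(k_s^2+8\Lambda^4)\Phi^2$. Hence $\varphi_s/\Phi$ is tame. At a time when $\Phi$ is attained, we thus have $\varphi\ge\Phi/2$ on an arc whose length has tame reciprocal. The integral of $\varphi$ over this arc is at most $m(\gamma)$. So $\Phi$ is tame, and then $\varphi_s$ is tame too.

Now use the second identity, first with $\psi=k$ and then with $\psi=\varphi$. In both cases $|\Box\psi_{ss}|$ is at most $5\Lambda^2|\psi_{ss}|$ plus a tame term, and $\Box\psi_s$ is tame. It follows that $\Box(\psi_{ss}^2+6\Lambda^2\psi_s^2)$ has a tame upper bound. Thus $k_{ss}$ and $\varphi_{ss}$ are tame. Since $\varphi\ge1/M$, the derivatives $f_s$ and $f_{ss}$ of $f=\log\varphi$ are tame as well.

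\textit{Step 3: the normal derivative.} In the foliated region, regard
\[
\partial_s=\tau\cdot\nabla,\qquad D_t=\partial_t+k\,\nu\cdot\nabla,\qquad D_c=\varphi\,\nu\cdot\nabla
\]
as vector fields. The formulas for normal variations read
\[
D_t\nu=-k_s\tau,\quad D_c\nu=-\varphi_s\tau,\quad D_c\tau=\varphi_s\nu,\quad D_ck=\varphi_{ss}+k^2\varphi=D_t\varphi .
\]
Hence
\[
[D_c,\partial_s]=k\varphi\,\partial_s,\qquad[D_c,D_t]=(\varphi k_s-k\varphi_s)\,\partial_s .
\]
By \eqref{jac}, $D_tf=f_{ss}+f_s^2+k^2$. Applying $D_c$, we find that $w=D_cf$ solves
\[
D_tw=w_{ss}+2f_sw_s+k\varphi\,\big(4f_{ss}+6f_s^2+2k^2\big).
\]
This equation has no term of order zero in $w$, and its source and initial values are tame. So $w$ is tame. Finally, differentiating $\nabla u=\nu/\varphi$ gives
\[
D^2u\,\tau=-\varphi^{-1}(k\tau+f_s\nu),\qquad D^2u\,\nu=-\varphi^{-2}(\varphi_s\tau+w\nu).
\]
Therefore $D^2u$ is tame.
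\end{proof}

We can now prove the planar regularity theorem.

\begin{theorem}\label{log}
Let $n=2$ and let $u_0$ be admissible and satisfy \eqref{L}. Then $u(\cdot,t)\in C^1(\R^2)$ for every $t>0$. Moreover, for each $t_1>0$ there is $C=C(t_1,L,\|u_0\|_{C^4})$ such that
\[
|\nabla u(x,t)-\nabla u(y,t)|\le\frac{C}{\log(1/|x-y|)}
\]
for all $t\ge t_1$ and $0<|x-y|<1$.
\end{theorem}

\begin{proof}
Fix $t\ge t_1$ and let $\mathcal G_t=\{x:(x,t)\in\mathcal G\}$. Define $V=\nabla u(\cdot,t)$ in $\mathcal G_t$ and $V=0$ elsewhere.

We first show that $V$ is continuous. It suffices to prove that, if $x_j\in\mathcal G_t$, $x_j\to x$ and $|V(x_j)|\ge g>0$, then $x\in\mathcal G_t$. Let $x_j\in\gamma_j(t)$. The curves $\gamma_j$ are periodic orbits of the field $\nabla^\perp u_0/|\nabla u_0|$, with periods in $[\sqrt{t_1},L]$. By Lemma \ref{mass} they lie in a fixed compact set on which $\nabla u_0\ne0$. A subsequence therefore converges to a periodic orbit $\gamma$, which is a regular curve. By Lemma \ref{discs}, $\gamma_j(t)$ encloses area at least $\pi(g/M)^2$. Hence $T(\gamma)=\lim T(\gamma_j)>t$, and $x\in\gamma(t)$ by continuous dependence.

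Next, $V=\nabla u(\cdot,t)$ almost everywhere. By (F3), if $x\notin\mathcal G_t$, then either $u(x,t)$ is a critical value of $u_0$, or $x$ is the extinction point of a regular curve with $T(\gamma)=t$. Such curves all enclose area $2\pi t$. They are disjoint and cannot be nested, so there are finitely many of them. The critical values form a null set, and the gradient of a Lipschitz function vanishes almost everywhere on the preimage of a null set. This proves the assertion. Since $V$ is continuous, $u(\cdot,t)$ is $C^1$ with gradient $V$.

Finally, let $h=|x-y|\in(0,1)$, let $C\ge1$ be the constant of Lemma \ref{hessian}, and put $g_0=2C/\log(1/h)$. Then $h^{1/2}<g_0$, and
\[
|DV|\le h^{-1/2}\qquad\text{wherever }|V|\ge g_0 .
\]
If $|V(x)|$ and $|V(y)|$ are both at most $2g_0$, then $|V(x)-V(y)|\le4g_0$. Suppose instead that $|V(x)|>2g_0$. Along the segment from $x$ to $y$, the field $V$ changes by at most $h^{1/2}<g_0$ for as long as $|V|\ge g_0$. So $|V|$ never drops to $g_0$ on the segment, and $|V(x)-V(y)|<g_0$.
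\end{proof}

\begin{remark}
Since $u$ is continuous and the modulus is uniform for $t\ge t_1$, the gradient $\nabla u$ is jointly continuous in $\R^2\times(0,\infty)$.
\end{remark}

\begin{remark}
Let $u_0=\chi\circ F$, where $F\to-\infty$ at infinity. Then \eqref{L} holds if $F$ is a Morse function, by the Morse lemma. It also holds if $F$ is real analytic, by Crofton's formula and the uniform bound on the number of components of the intersections of its level sets with line segments in a fixed disc. We do not know whether \eqref{L} can be dropped.
\end{remark}

\section{Optimality of the logarithmic modulus}

It remains to show that Theorem \ref{log} is sharp. The mass $m(\gamma)$ is the period of $\gamma$ as an orbit of the Hamiltonian field $\nabla^\perp u_0$. It diverges logarithmically along orbits which approach a separatrix loop of a nondegenerate saddle. Nothing more is needed for a lower bound on the modulus.

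\begin{theorem}\label{sharp}
Let $n=2$ and let $u_0$ be admissible and satisfy \eqref{L}. Suppose that $\gamma_c\subset\{u_0=c\}$, $0<c\le c_0<1$, is a smooth family of regular curves, each enclosing area at least $A>0$. Suppose also that
\[
m(\gamma_c)\le C_0\log(1/c),\qquad m(\gamma_c)\to\infty\ \text{ as }c\to0 .
\]
Then for every $t\in(0,A/2\pi)$ there is $b>0$ such that, for all small $h>0$,
\[
\sup_{|x-y|\le h}|\nabla u(x,t)-\nabla u(y,t)|\ge\frac{b}{\log(1/h)} .
\]
\end{theorem}

\begin{proof}
The curves $\gamma_c(t)$ enclose area at least $A-2\pi t$, so their lengths are bounded below. The integral of $1/|\nabla u|$ over $\gamma_c(t)$ is $m(\gamma_c)$. Hence there is a point $x_c\in\gamma_c(t)$ with
\[
g_c:=|\nabla u(x_c,t)|\ge\frac{b_1}{\log(1/c)},
\]
where $b_1>0$ does not depend on $c$. By Lemma \ref{harnack}, we can choose $c'\in(0,c)$ such that $|\nabla u|\le g_c/2$ on $\gamma_{c'}(t)$.

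The area of the annulus between $\gamma_c(t)$ and $\gamma_{c'}(t)$ does not depend on $t$. By the coarea formula, it equals
\[
\int_{c'}^c m(\gamma_\sigma)\,d\sigma\le C_0\,c\,\big(1+\log(1/c)\big).
\]
Let $\rho=c^{1/3}$. For small $c$, this area is less than $\pi\rho^2$, and $\rho<g_c/M$. Consider the open disc of radius $\rho$ which is tangent to $\gamma_c(t)$ at $x_c$, on the side of the annulus. It does not meet $\gamma_c(t)$, by Lemma \ref{discs}, and it is too large to lie in the annulus. So it contains a point $y\in\gamma_{c'}(t)$. Then $|x_c-y|\le2c^{1/3}$, while
\[
|\nabla u(x_c,t)-\nabla u(y,t)|\ge\frac{b_1}{2\log(1/c)} .
\]
Taking $c=(h/2)^3$ completes the proof.
\end{proof}

\begin{corollary}
Let $n=2$ and $u_0(x_1,z)=\chi(z^2-z^4-x_1^2)$. For all small $t>0$, the modulus of continuity of $\nabla u(\cdot,t)$ is comparable to $1/\log(1/h)$ as $h\to0$. In particular $u(\cdot,t)$ is $C^1$, but it is not $C^{1,\alpha}$ for any $\alpha>0$.
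\end{corollary}

\begin{proof}
The regular curves are bounded quartic curves, so \eqref{L} holds and Theorem \ref{log} applies. For $0<c\le\frac18$, the part of $\{u_0=c\}$ in $\{z>0\}$ is the regular curve
\[
\gamma_c:\quad x_1^2=(z^2-z_-^2)(z_+^2-z^2),
\]
where $z_-\sim\sqrt c$ and $z_+\to1$ as $c\to0$. For $c<\frac18$ it encloses $\gamma_{1/8}$. Its mass is
\[
m(\gamma_c)=\int_{z_-}^{z_+}\frac{dz}{\sqrt{(z^2-z_-^2)(z_+^2-z^2)}},
\]
which is comparable to $\log(1/c)$. Theorem \ref{sharp} gives the lower bound.
\end{proof}

\end{document}
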